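\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cG}{\mathcal G}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\inte}{\operatorname{int}}

\newtheorem{thm}{\sc Theorem}
\newtheorem{prop}{\sc Proposition}
\newtheorem{lemma}{\sc Lemma}
\newtheorem{cor}{\sc Corollary}
\theoremstyle{definition}
\newtheorem{defi}{\it Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Pseudo-rotations far from translations]{On pseudo-rotations of the torus which stay away from translations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study homeomorphisms of $\T^n$ whose rotation set is a single totally irrational vector. For $n\le 2$, such a diffeomorphism can be conjugated arbitrarily $C^0$-close to a translation. We show that this fails for every $n\geq 6$ and every such vector, even for $C^1$ diffeomorphisms with bounded mean motion which are topologically isotopic to the identity. Our examples are not limits of periodic homeomorphisms or of conjugates of translations either. We also obtain minimal, uniquely ergodic, volume preserving homeomorphisms with the same two properties. The obstruction is the isotopy class of a renormalization.
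\end{abstract}

\maketitle

\section{Introduction}

A circle homeomorphism with irrational rotation number need not be conjugate to a rotation, as Denjoy's examples show. It is however conjugate to a rotation in an approximate sense: it has conjugates converging to the rotation, and it is a limit of conjugates of the rotation. Both facts remain true in the $C^1$ topology \cite{BG}. In higher dimension, the natural candidates for such a statement are the following maps.

\begin{defi}
A homeomorphism $f$ of $\T^n=\R^n/\Z^n$, homotopic to the identity, is a \emph{pseudo-rotation} with rotation vector $\alpha\in\R^n$ if it has a lift $F$ such that $(F^m(x)-x)/m\to\alpha$ uniformly in $x$. It has \emph{bounded mean motion} if $F^m(x)-x-m\alpha$ is bounded uniformly in $m\in\Z$ and $x\in\R^n$. The vector $\alpha$ is \emph{totally irrational} if $1,\alpha_1,\dots,\alpha_n$ are rationally independent.
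\end{defi}

We write $R_\alpha$ for the translation of $\T^n$ by $\alpha$. All limits below are uniform limits. The one-dimensional picture leads to two questions about a pseudo-rotation $f$ with totally irrational vector $\alpha$.

\begin{center}
\emph{Is $R_\alpha$ a limit of conjugates of $f$?\quad Is $f$ a limit of conjugates of $R_\alpha$?}
\end{center}

Kwapisz \cite{K} answered the first question positively for diffeomorphisms of $\T^2$. B\'eguin, Crovisier, Le Roux and Patou \cite{BCLP} did so for homeomorphisms of the closed annulus, and Militon \cite{Mi} treated further surfaces with boundary. In the direction of the second question, Bramham \cite{Br} and Le Calvez \cite{LC} showed that area preserving irrational pseudo-rotations of the disc, of class $C^\infty$ and $C^1$ respectively, are limits of periodic homeomorphisms. These proofs are specific to surfaces. As far as we know, both questions have been open on $\T^n$ for all $n\geq3$.

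In this paper, we show that both answers are negative as soon as $n\geq 6$.

\begin{thm}\label{main1}
Let $n\geq6$, and let $\alpha\in\R^n$ be totally irrational. There is a $C^1$ pseudo-rotation $f$ of $\T^n$ with rotation vector $\alpha$ and bounded mean motion, topologically isotopic to the identity, such that:
\begin{enumerate}
\item[(A)] the closure of $\{hfh^{-1}\mid h\in\Homeo(\T^n)\}$ contains no translation other than, possibly, the identity; in particular it does not contain $R_\alpha$;
\item[(B)] some $C^0$ neighbourhood of $f$ contains no homeomorphism of finite order, and no homeomorphism conjugate to a translation.
\end{enumerate}
\end{thm}

The map in Theorem \ref{main1} has wandering domains. Our second result shows that they are not responsible for the phenomenon.

\begin{thm}\label{main2}
For $n$ and $\alpha$ as in Theorem \ref{main1}, there are pseudo-rotations $g_1,g_2,\dots$ of $\T^n$ with rotation vector $\alpha$ and with the following properties. Each $g_j$ is isotopic to the identity, is minimal and uniquely ergodic, preserves the Lebesgue measure, has zero topological entropy, and satisfies {\rm(A)} and {\rm(B)}. For $j\neq l$, the map $g_j$ is not a limit of maps $hg_lh^{-1}$ with $h$ homotopic to the identity.
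\end{thm}

On the circle, the set of maps with a given irrational rotation number is connected \cite{He}. The invariant behind our theorems shows that this fails too.

\begin{cor}
For $n$ and $\alpha$ as above, the space of pseudo-rotations of $\T^n$ which are isotopic to the identity and have rotation vector $\alpha$ has infinitely many connected components.
\end{cor}

\begin{proof}
Each such map has a unique lift $F$ with rotation vector $\alpha$, and $F$ depends continuously on the map. Fix a primitive integral form $u$ with $u(\alpha)>0$. By Lemma \ref{type}, the type of $(F,u)$ is locally constant. By Proposition \ref{compute}, it takes infinitely many values.
\end{proof}

\subsection{Background and further perspective}
In high dimension there are homeomorphisms of $\T^n$ which are homotopic but not isotopic to the identity. This was discovered by Hatcher \cite{Ha} and by Hsiang and Sharpe \cite{HS}, building on the work of Hatcher and Wagoner \cite{HW}. The same isotopy classes were used by Sikorav \cite{Si} to study closed non-singular $1$-forms on tori, and by Farrell and Gogolev \cite{FG} to disconnect spaces of Anosov diffeomorphisms. A map in such a class obviously has no conjugate near a translation. The point of Theorems \ref{main1} and \ref{main2} is that our maps \emph{are} isotopic to the identity. The exotic class only appears after a renormalization.

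We do not treat the dimensions $3$, $4$ and $5$. The method cannot work for $n=3$, since homotopic homeomorphisms of $\T^3$ are isotopic. We also do not know whether there are $C^\infty$ examples: our construction starts from a Denjoy counterexample on the circle.

\subsection{Idea of the proof}
A lift $F$ and the integer translations generate an action of $\Z^{n+1}$ on $\R^n$. Instead of dividing $\R^n$ by the translations, we divide it by $F$ and $n-1$ of the translations. The remaining translation acts on the quotient. This is the usual renormalization of commuting maps, see \cite{Y} for the circle. The isotopy class of the renormalized map is invariant under conjugacy, locally constant in $F$, and trivial for translations. This is shown in Section \ref{prelim}.

In Section \ref{denjoy} we take the time one map of a Denjoy flow. It shifts a wandering tube $\R\times B$, where $B$ is a ball. In Section \ref{pert} we perturb it on a compact piece of the tube. The orbits then define a transition map between the two ends of the tube, which is a diffeomorphism of $S^1\times B$. This is an analogue of Mather's invariant for interval diffeomorphisms, see \cite{Y}. We arrange that the transition map is exotic. The perturbation is supported in a ball, so the isotopy class of $f$ does not change. After renormalization, however, the tube closes up into an essential solid torus, and the exotic class becomes visible.

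Minimal examples are found in the closure of the conjugacy class, by a Baire argument in the manner of Fathi and Herman \cite{FH}. The density step spreads a large correction in small increments over a long orbit segment, a technique also used in \cite{ABD,BG,Z}. The theorems are proved in Section \ref{proofs}.

\smallskip
\noindent\textbf{Notation.} We fix $n\geq6$ and a totally irrational $\alpha$. We write $T_a(x)=x+a$, and use the maximum norm on $\R^n$. We denote by $\cG$ the group of homeomorphisms of $\R^n$ which commute with $T_z$ for all $z\in\Z^n$. With the topology of uniform convergence it is a Polish group. Its elements are the lifts of the homeomorphisms of $\T^n$ homotopic to the identity. We let $B$ be the closed Euclidean unit ball of $\R^{n-1}$, we let $S^1=\R/\Z$, and we set $\tau(t,y)=(t+1,y)$ on $\R\times B$. A \emph{primitive form} is a linear map $u:\R^n\to\R$ with $u(\Z^n)=\Z$. Isotopies are topological unless stated otherwise.

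\section{Preliminary}\label{prelim}

\subsection{Exotic isotopy classes}
A \emph{concordance} of a compact smooth manifold $N$ is a diffeomorphism of $N\times[0,1]$ which is the identity on $N\times\{0\}\cup\partial N\times[0,1]$. Its \emph{top} is its restriction to $N\times\{1\}$. We use the following two results.

\begin{enumerate}
\item[(H1)] Let $N$ be a compact aspherical smooth $n$-manifold whose fundamental group $\pi$ is free abelian. The group of smooth isotopy classes of concordances of $N$ is the $\Z/2$-vector space with basis $\pi\setminus\{0\}$. This identification is natural under embeddings of codimension zero. See \cite{HW} and \cite[\S3]{Ha}; the correction in \cite{I} does not affect aspherical manifolds.
\item[(H2)] For $v\in\Z^n\setminus\{0\}$, let $\omega_v\in\pi_0\Homeo(\T^n)$ be the class of the top of a concordance of $\T^n$ representing $v$. Then $\omega_v=\omega_{-v}$. The kernel of $\pi_0\Homeo(\T^n)\to\GL(n,\Z)$ is a $\Z/2$-vector space, and the classes $\omega_v$, with $v\in(\Z^n\setminus\{0\})/\pm$, form a basis of it. See \cite[Theorem 4.1 and its proof]{Ha} and \cite{HS}.
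\end{enumerate}

The group $\pi_0\Homeo(\T^n)$ is generated by this abelian kernel and by the linear maps. By naturality, $A\in\GL(n,\Z)$ conjugates $\omega_v$ to $\omega_{Av}$. Hence, for primitive vectors $w,w'$ and integers $j,l\geq1$,
\begin{equation}\label{conjclass}
\omega_{jw}\ \text{is conjugate to}\ \omega_{lw'}\quad\text{if and only if}\quad j=l .
\end{equation}

For $j\geq1$, let $K_j$ be the top of a concordance of $S^1\times B$ which represents $j\in\Z=\pi_1(S^1\times B)$ and is the identity near the lateral boundary. Let $\kappa:S^1\times\inte B\to\T^n$ be a topological embedding. For a homeomorphism $K$ with compact support in $S^1\times\inte B$, we denote by $\kappa_*K$ the extension of $\kappa K\kappa^{-1}$ by the identity.

\begin{lemma}\label{tubeclass}
If $\kappa$ sends the generator of the fundamental group to $w\neq0$, then the isotopy class of $\kappa_*K_j$ is $\omega_{jw}$.
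\end{lemma}

\begin{proof}
If $\kappa$ is smooth, this follows from (H1) and (H2). In general, pull back the smooth structure of $\T^n$ to $W=S^1\times\inte B$. Since $n\geq5$, smooth structures on $W$ are classified up to isotopy by $[W,\mathrm{Top}/O]$, see \cite[Essay IV]{KS}. This set is a point because $\mathrm{Top}/O$ is $2$-connected. So there is an isotopy $(\theta_r)_{r\in[0,1]}$ of $W$ such that $\theta_0=\Id$ and $\kappa\theta_1$ is a smooth embedding. The maps $\theta_rK_j\theta_r^{-1}$ are supported in a common compact set. Thus $\kappa_*K_j$ is isotopic to $(\kappa\theta_1)_*K_j$.
\end{proof}

\subsection{The type of a lift}
Let $u$ be a primitive form. We say that $F\in\cG$ is \emph{$u$-positive} if there is $N\geq1$ with $u(F^N(x)-x)>0$ for all $x$. By periodicity, this is an open condition on $F$. It is equivalent to requiring that $u(F^m(x)-x)\to+\infty$ uniformly as $m\to+\infty$. A lift with rotation vector $\alpha$ is $u$-positive if and only if $u(\alpha)>0$.

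Let $L=\Z^n\cap\ker u$, and choose $e\in\Z^n$ with $u(e)=1$. The form $u$ is a proper function on $V=\R^n/L$. Therefore a $u$-positive $F$ generates a free, proper and cocompact action of $\Z$ on $V$. The quotient
\[
M(F,u)=V/\langle F\rangle
\]
is a closed topological manifold. The translation $T_e$ induces a homeomorphism $\mathcal R(F,u)$ of $M(F,u)$, which does not depend on the choice of $e$.

\begin{defi}
The \emph{type} of $(F,u)$ is the pair formed by $M(F,u)$ and the isotopy class of $\mathcal R(F,u)$, considered up to homeomorphism. We say that the type is $0$ if it is that of the identity class of $\T^n$. We say that it is $j\geq1$ if it is that of $(\T^n,\omega_{jw})$ with $w$ primitive.
\end{defi}

By (H2) and \eqref{conjclass}, the types $0,1,2,\dots$ are pairwise distinct.

\begin{lemma}\label{type}
The type has the following properties.
\begin{enumerate}
\item If $u(a)>0$, then $(T_a,u)$ has type $0$.
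\item Let $H$ be a lift of a homeomorphism of $\T^n$ with linear part $A\in\GL(n,\Z)$. Then $F$ is $u$-positive if and only if $HFH^{-1}$ is $uA^{-1}$-positive. In this case $(F,u)$ and $(HFH^{-1},uA^{-1})$ have the same type.
\item The type of $(F,u)$ is constant along paths of $u$-positive lifts. It is locally constant on the set of $u$-positive lifts.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), $M(T_a,u)=\R^n/(L+\Z a)$ is a torus and $\mathcal R(T_a,u)$ is a translation.

For (2), the first claim holds because $H-A$ is bounded. Since $HT_z=T_{Az}H$ for $z\in\Z^n$, the map $H$ induces a homeomorphism between the two quotients, and it conjugates the two renormalized maps.

For (3), let $(F_r)_{r\in[0,1]}$ be a path of $u$-positive lifts. By compactness, there are $N\geq1$ and $c>0$ with $u(F_r^N(x)-x)\geq c$ for all $r$ and $x$. Hence $(x,r)\mapsto(F_r(x),r)$ generates a free, proper and cocompact action on $V\times[0,1]$. Let $E$ be the quotient. The projection $E\to[0,1]$ is a proper topological submersion with fibres $M(F_r,u)$. By \cite[Essay II, \S1]{KS} it is a fibre bundle, so $E\cong M(F_0,u)\times[0,1]$ over $[0,1]$. The map $T_e\times\Id$ induces a homeomorphism of $E$ preserving each fibre. In the trivialization it is an isotopy, which proves the first claim. The second claim follows because $\Homeo(\T^n)$, and hence $\cG$, is locally path connected \cite{EK}.
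\end{proof}

\begin{prop}\label{criterion}
Let $f$ be a pseudo-rotation, and let $F$ be its lift with rotation vector $\alpha$. Assume that there is $j\geq1$ such that $(F,u)$ has type $j$ for every primitive form $u$ with $u(\alpha)>0$. Then $f$ satisfies {\rm(A)} and {\rm(B)}.
\end{prop}

\begin{proof}
Let $\gamma\in\R^n\setminus\Z^n$, and let $\delta\in(0,\frac12]$ be its distance to $\Z^n$. By \cite{EK}, there is $\varepsilon>0$ such that every homeomorphism $\varepsilon$-close to $R_\gamma$ is joined to $R_\gamma$ by a path of homeomorphisms $\delta/2$-close to $R_\gamma$.

Suppose that $hfh^{-1}$ is $\varepsilon$-close to $R_\gamma$. Let $H$ be a lift of $h$, with linear part $A$. Lifting the path, we join $HFH^{-1}$ to some $T_a$, with $a\in\gamma+\Z^n$, through lifts which are $\delta/2$-close to $T_a$. Some coordinate form, taken with a suitable sign, is a primitive form $u'$ with $u'(a)\geq\delta$. All lifts in the path are $u'$-positive. By Lemma \ref{type}, $F$ is $u'A$-positive and $(F,u'A)$ has type $0$. This contradicts the hypothesis, and proves (A).

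Now fix $u$ with $u(\alpha)>0$. By Lemma \ref{type}(3), every $f'$ close to $f$ has a $u$-positive lift $F'$ such that $(F',u)$ has type $j$. If $f'$ were conjugate to a translation, we would have $F'=HT_aH^{-1}$ for some $a$ and some lift $H$ of the conjugacy. By Lemma \ref{type}(1),(2), the type would be $0$. So $f'$ is not conjugate to a translation. By Lemma \ref{finite} in the Appendix, $f'$ does not have finite order either.
\end{proof}

\section{A Denjoy flow}\label{denjoy}

Set $\beta_i=\alpha_i/\alpha_1$ for $2\leq i\leq n$, and $\beta=(\beta_2,\dots,\beta_n)$. The number $\beta_2$ is irrational. Let $D:\R\to\R$ be the lift of a $C^1$ Denjoy counterexample with rotation number $\beta_2$ and a single orbit of gaps, see \cite[Chapter X]{He}. Thus there is an open interval $I=(a_0,a_1)$ such that the closed intervals $D^m(\overline I)+k$, for $m,k\in\Z$, are pairwise disjoint. The complement $C$ of the union of their interiors is the lift of the minimal Cantor set. There is a continuous non-decreasing map $p:\R\to\R$, commuting with integer translations, such that $p\circ D=p+\beta_2$. Its non-trivial fibres are exactly these closed intervals.

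Let $\lambda:[0,1]\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ near $1$. We set
\[
D_s=(1-\lambda(s))\Id+\lambda(s)D+(s-\lambda(s))\beta_2,\qquad s\in[0,1],
\]
and extend this family to $s\in\R$ by $D_{s+1}=D_s\circ D$. For $x=(x_2,\dots,x_n)\in\R^{n-1}$, we define
\[
P_s(x)=(D_s(x_2),x_3+s\beta_3,\dots,x_n+s\beta_n),\qquad P=P_1,\qquad\Theta(s,x)=(s,P_s(x)).
\]
Then $\Theta$ is a $C^1$ diffeomorphism of $\R^n$. Since $|D^m(x_2)-x_2-m\beta_2|<1$, we have
\begin{equation}\label{bounded}
\sup_{s,x}|P_s(x)-x-s\beta|<\infty .
\end{equation}
In the coordinates $\Theta$, the translation by $(m,v)\in\Z\times\Z^{n-1}$ reads
\begin{equation}\label{deck}
(s,x)\mapsto(s+m,P^{-m}(x)+v).
\end{equation}
Hence the flow $\Theta(s,x)\mapsto\Theta(s+\alpha_1t,x)$ commutes with the integer translations. Let $F_0\in\cG$ be its time one map, and let $f_0$ be the induced diffeomorphism of $\T^n$. By \eqref{bounded}, $f_0$ is a pseudo-rotation with vector $\alpha$ and bounded mean motion.

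\begin{lemma}\label{untwisted}
If $u(\alpha)>0$, then $(F_0,u)$ has type $0$.
\end{lemma}

\begin{proof}
For $r\in[0,1)$, the map $p_r=(1-r)\Id+rp$ is a homeomorphism of $\R$. Set $D^{(r)}=p_rDp_r^{-1}$. We have
\[
D^{(r)}(p_r(x))-p_r(x)=(1-r)(D(x)-x)+r\beta_2 .
\]
So the path $D^{(r)}$ extends continuously to $r=1$ by $D^{(1)}(x)=x+\beta_2$. All these maps have rotation number $\beta_2$. Repeat the construction of $F_0$ with $D^{(r)}$ in place of $D$. This gives a path in $\cG$ from $F_0$ to $T_\alpha$, along which the rotation vector is $\alpha$. We conclude by Lemma \ref{type}.
\end{proof}

Let $\Lambda\subset\T^n$ be the projection of $\Theta(\R\times C\times\R^{n-2})$. It is closed and invariant under $f_0$.

\begin{lemma}\label{ue}
The map $f_0$ has a unique invariant probability measure, and this measure has zero entropy. The set $\Lambda$ is minimal.
\end{lemma}

\begin{proof}
The formula
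\[
\Theta(s,x)\mapsto(s,\ p(x_2)+s\beta_2,\ x_3+s\beta_3,\ \dots,\ x_n+s\beta_n)
\]
induces a semiconjugacy from $f_0$ to $R_\alpha$. The points with a non-trivial fibre lie in the projection of countably many hyperplanes, so they form a Lebesgue null set. Since $R_\alpha$ is uniquely ergodic, the first claim follows. Any non-empty closed invariant set maps onto $\T^n$, so it contains all the points which are alone in their fibre. These points form a dense subset of $\Lambda$. This proves the second claim.
\end{proof}

Choose an affine embedding $b:B\to I\times(0,1)^{n-2}$, and set
\[
\iota(t,y)=\Theta(\alpha_1t,b(y)),\qquad\iota_z=T_z\circ\iota,\qquad U_z=\iota_z(\R\times B)\quad(z\in\Z^n).
\]
Each $\iota_z$ is a proper $C^1$ embedding of $\R\times B$, and $F_0\iota_z=\iota_z\tau$. By \eqref{deck}, the tubes $U_z$ are pairwise disjoint. By \eqref{bounded},
\begin{equation}\label{tube}
\sup_{t,y}|\iota(t,y)-t\alpha|<\infty .
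\end{equation}

\section{Perturbations along a wandering tube}\label{pert}

In this section we fix an integer $j\geq1$. Let $K$ be a diffeomorphism of $S^1\times B$ which is the identity near the boundary. We denote by $\widetilde K$ the lift of $K$ to $\R\times B$ which is the identity near the boundary. It commutes with $\tau$.

\subsection{Realization of a transition map}

\begin{lemma}\label{interp}
There are a constant $c>0$, a diffeomorphism $K$ of $S^1\times B$ and a diffeomorphism $h_+$ of $\R\times B$, both equal to the identity near the boundary, such that:
\begin{enumerate}
\item $K$ is isotopic to $K_j$ through homeomorphisms supported in a compact subset of $S^1\times\inte B$;
\item $h_+=\widetilde K$ on $\{t\leq0\}$, and $h_+=\Id$ on $\{t\geq c\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $c>0$ so that the disc $\Sigma_0=\widetilde K_j(\{0\}\times B)$ lies in $\{t<c\}$. Let $W$ be the compact region of $\R\times B$ between $\Sigma_0$ and $\Sigma_1=\{c\}\times B$. The two remaining pieces of $\R\times B$ are $\widetilde K_j((-\infty,0]\times B)$ and $[c,\infty)\times B$. They deformation retract onto $\Sigma_0$ and $\Sigma_1$, so $W$ is contractible. Thus $W$ is a simply connected $h$-cobordism of dimension $n\geq6$ between two discs, and it is a product near $[0,c]\times\partial B$.

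By the relative $h$-cobordism theorem \cite{Mil} and the uniqueness of collars, there is a diffeomorphism $h:[0,c]\times B\to W$ with the following properties. It equals $\widetilde K_j$ near $\{0\}\times B$. It is the identity near $[0,c]\times\partial B$. It equals $\Id\times\psi$ near $\{c\}\times B$, where $\psi$ is a diffeomorphism of $B$ equal to the identity near $\partial B$. Extend $h$ by $\widetilde K_j$ on $\{t\leq0\}$ and by $\Id\times\psi$ on $\{t\geq c\}$. We set
\[
h_+=(\Id\times\psi)^{-1}h,\qquad K=(\Id\times\psi)^{-1}K_j .
\]
Then (2) holds by construction, and (1) follows from Alexander's trick applied to $\psi$.
\end{proof}

Set $h_-=\widetilde K^{-1}h_+$. This map is the identity on $\{t\leq0\}$. As $\widetilde K$ commutes with $\tau$, we can define
\[
\tau'=h_+^{-1}\tau h_+=h_-^{-1}\tau h_- .
\]
By Lemma \ref{interp}(2), $\tau'$ equals $\tau$ outside $[-1,c]\times B$. It also equals $\tau$ near the boundary. We define
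\[
F=\iota_z\tau'\iota_z^{-1}\ \text{ on }U_z\ \ (z\in\Z^n),\qquad F=F_0\ \text{ outside }\bigcup_zU_z .
\]

\begin{lemma}\label{props}
The map $F$ belongs to $\cG$. It induces a $C^1$ pseudo-rotation $f$ with vector $\alpha$ and bounded mean motion, which is isotopic to the identity. Moreover, $f$ is uniquely ergodic, it has zero topological entropy, and $\Lambda$ is its only minimal set.
\end{lemma}

\begin{proof}
The map $F_0^{-1}F$ is supported in the sets $\iota_z([-1,c]\times B)$. These are the pairwise disjoint integer translates of one compact ball. So $F\in\cG$, and $f$ is a $C^1$ diffeomorphism. By Alexander's trick $f$ is isotopic to $f_0$, which is the time one map of a flow.

We have $(\tau')^m=h_+^{-1}\tau^mh_+$, and $h_+$ moves points by a bounded amount. With \eqref{tube}, this bounds $F^m(x)-x-m\alpha$ on the tubes. The complement of the tubes is invariant, and there $F=F_0$.

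On the projection of $U_0$, the map $f$ is Borel conjugate to $\tau$. So this set is null for every $f$-invariant probability measure, and every such measure is invariant under $f_0$. Also $f=f_0$ on $\Lambda$. The last claims now follow from Lemma \ref{ue} and the variational principle.
\end{proof}

\subsection{Computation of the type}

\begin{prop}\label{compute}
For every primitive form $u$ with $u(\alpha)>0$, the pair $(F,u)$ has type $j$.
\end{prop}

\begin{proof}
Let $L$ and $e$ be as in Section \ref{prelim}. For $z\in\Z^n$, set $h_z=h_-$ if $u(z)\geq0$, and $h_z=h_+$ if $u(z)<0$. We define
\[
H=\iota_zh_z\iota_z^{-1}\ \text{ on }U_z,\qquad H=\Id\ \text{ outside }\bigcup_zU_z .
\]

We first check that $H$ is a homeomorphism. It is the identity outside the closed sets
\[
\iota_z([0,\infty)\times B)\ \ (u(z)\geq0),\qquad\iota_z((-\infty,c]\times B)\ \ (u(z)<0),
\]
and on their boundaries. It suffices to show that this family is locally finite. Suppose that a point $\iota_z(t,y)$ of one of these sets lies in a given compact set. By \eqref{tube}, $z+t\alpha$ is bounded, and hence so is $u(z)+tu(\alpha)$. In the first case both terms are non-negative, and in the second case both are bounded above. In either case $t$ is bounded, and therefore so is $z$. This proves local finiteness.

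The map $H$ commutes with the translations in $L$, and $HFH^{-1}=F_0$ by the definition of $\tau'$. So $H$ induces a homeomorphism $M(F,u)\to M(F_0,u)$. This homeomorphism conjugates $\mathcal R(F,u)$ to the map induced by $HT_eH^{-1}$. On $U_z$ we have
\[
HT_eH^{-1}=T_e\circ\iota_z\,h_{z+e}h_z^{-1}\,\iota_z^{-1},
\]
and outside the tubes $HT_eH^{-1}=T_e$. Moreover,
\[
h_{z+e}h_z^{-1}=\begin{cases}h_-h_+^{-1}=\widetilde K^{-1}&\text{if }u(z)=-1,\\ \Id&\text{otherwise.}\end{cases}
\]

The tubes with $u(z)=-1$ are the translates of $U_{-e}$ by $L$. They are pairwise disjoint, so $\iota_{-e}$ induces an embedding $\kappa:S^1\times B\to M(F_0,u)$. We have shown that $\mathcal R(F,u)$ is conjugate to
\[
\mathcal R(F_0,u)\circ\kappa_*K^{-1}.
\]
By Lemma \ref{untwisted}, $M(F_0,u)$ is homeomorphic to $\T^n$ and $\mathcal R(F_0,u)$ is isotopic to the identity. The fundamental group of $M(F_0,u)$ is $L\oplus\langle F_0\rangle$, and $\kappa$ sends the generator to the primitive element $w=F_0$. By Lemma \ref{interp}(1) and Lemma \ref{tubeclass}, the class of $\kappa_*K^{-1}$ is $\omega_{jw}^{-1}=\omega_{jw}$.
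\end{proof}

\subsection{Moving the minimal set}

\begin{lemma}\label{push}
For every non-empty open set $O\subset\T^n$ and every $\varepsilon>0$, there is $G\in\cG$ such that $\sup|GFG^{-1}-F|<\varepsilon$, and such that the homeomorphism of $\T^n$ induced by $G$ sends a point of $\Lambda$ into $O$.
\end{lemma}

\begin{proof}
We may assume that $O\cap\Lambda=\emptyset$. We first join $\Lambda$ to $O$ by an arc whose iterates are disjoint and equicontinuous.

Let $S=\Theta(\R\times\overline I\times\R^{n-2})$ and $Z=\{0\}^2\times\Z^{n-2}$. By \eqref{deck}, the slab $S$ is preserved by $Z$ and is disjoint from its other integer translates. It contains the tubes $U_z$ with $z\in Z$, which form a locally finite family, and it meets no other tube. Let $H_1$ be equal to $\iota_zh_+\iota_z^{-1}$ on $U_z$ for $z\in Z$, and to the identity elsewhere. Then $H_1$ is a homeomorphism of $\R^n$ which commutes with $Z$, and $F=H_1^{-1}F_0H_1$ on $S$. Set $\Psi=H_1^{-1}\Theta$.

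The interior of $S$ projects onto $\T^n\setminus\Lambda$. So there is a point $\Psi(s_0,x_0,w_0)$, with $x_0\in I$ and $w_0\in\R^{n-2}$, which projects into $O$. We define
\[
\gamma(r)=\Psi\big(s_0,\ a_0+r(x_0-a_0),\ w_0\big),\qquad r\in[0,1].
\]
The point $\gamma(0)$ projects into $\Lambda$, and $\gamma(1)$ projects into $O$. For $m\in\Z$,
\[
F^m\gamma(r)=\Psi\big(s_0+m\alpha_1,\ a_0+r(x_0-a_0),\ w_0\big).
\]
Hence the arcs $T_zF^m\gamma$, for $z\in\Z^n$ and $m\in\Z$, are pairwise disjoint.

The lengths of the intervals $D^m(\overline I)$ tend to $0$ as $|m|\to\infty$, so the maps $D^m|_{\overline I}$ are equicontinuous. Thus $\Theta$ is uniformly continuous on $\R\times\overline I\times\R^{n-2}$. The map $h_+^{-1}$ is uniformly continuous by Lemma \ref{interp}(2), and therefore so is $\Theta^{-1}H_1^{-1}\Theta$. It follows that $\Psi$ is uniformly continuous on $\R\times\overline I\times\R^{n-2}$. So there is $N\geq1$ such that
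\begin{equation}\label{equi}
|F^m\gamma(r)-F^m\gamma(r')|<\varepsilon/4\qquad\text{for all }m\in\Z\text{ and }|r-r'|\leq1/N .
\end{equation}

We now push slowly along these arcs. For $\delta>0$, let $Q=[-\delta,1+\delta]\times\delta B$. Composing $\Psi$ with a fixed affine map, we get an embedding $\varphi:Q\to\R^n$ with $\varphi(r,0)=\gamma(r)$ for $r\in[0,1]$. Set $\varphi_{z,m}=T_zF^m\varphi$. We take $\delta$ so small that the sets $\varphi_{z,m}(Q)$, for $z\in\Z^n$ and $|m|\leq N$, are pairwise disjoint, and that
\begin{equation}\label{thin}
|F^m\varphi(r,y)-F^m\gamma(\bar r)|<\varepsilon/4\qquad\text{for all }(r,y)\in Q\text{ and }|m|\leq N .
\end{equation}
Here $\bar r$ is the point of $[0,1]$ closest to $r$.

For $\theta\in[0,1]$, let $\ell_\theta$ be the increasing homeomorphism of $[-\delta,1+\delta]$ which sends $0$ to $\theta$ and is affine on each side of $0$. Then $|\ell_\theta-\ell_{\theta'}|\leq|\theta-\theta'|$. The map
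\[
k_\theta(r,y)=\big(\ell_{\theta(1-\|y\|_2/\delta)}(r),\,y\big)
\]
is a homeomorphism of $Q$ equal to the identity on $\partial Q$, and $k_0=\Id$. Set $\theta_m=\max(0,1-|m|/N)$. We define $G\in\cG$ by
\[
G=\varphi_{z,m}\,k_{\theta_m}\,\varphi_{z,m}^{-1}\ \text{ on }\varphi_{z,m}(Q)\qquad(z\in\Z^n,\ |m|\leq N),
\]
and by the identity elsewhere. Then $G(\gamma(0))=\gamma(1)$.

The commutator $GFG^{-1}F^{-1}$ is the identity outside the sets $\varphi_{z,m}(Q)$ with $|m|\leq N$. In the chart $\varphi_{z,m}$ it equals $k_{\theta_m}k_{\theta_{m-1}}^{-1}$, which changes $r$ by at most $1/N$. By \eqref{equi} and \eqref{thin}, it moves every point by less than $3\varepsilon/4$. This gives the required estimate.
\end{proof}

\section{Proof of the main results}\label{proofs}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $f$ be the map constructed in Section \ref{pert} with $j=1$. The theorem follows from Lemma \ref{props}, Proposition \ref{compute} and Proposition \ref{criterion}.
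\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Fix $j\geq1$, and let $F$ be as in Section \ref{pert}. Set $\mathcal C=\{HFH^{-1}\mid H\in\cG\}$. Its closure $\overline{\mathcal C}$ in $\cG$ is a Baire space. For $G\in\overline{\mathcal C}$, we denote by $g$ the induced map of $\T^n$.

Fix a countable basis of non-empty open sets $O\subset\T^n$, a countable dense set of functions $\phi\in C^0(\T^n,\R)$, and a sequence of finite open covers $\mathcal U$ of $\T^n$ with mesh tending to $0$. For these data and for each integer $k\geq1$, consider the following conditions on $G$:
\begin{enumerate}
\item for some $N\geq1$, we have $\sup_x|G^N(x)-x-N\alpha|<N/k$;
\item for some $N\geq1$, the oscillation of $\frac1N\sum_{m=0}^{N-1}\phi\circ g^m$ is less than $1/k$;
\item for some $N\geq1$, the cover $\bigvee_{m=0}^{N-1}g^{-m}\mathcal U$ has a subcover with fewer than $e^{N/k}$ elements;
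\item for some $N\geq1$, we have $\bigcup_{m=0}^Ng^{-m}(O)=\T^n$.
\end{enumerate}
Each condition is open. By Lemma \ref{props}, conditions (1)--(3) hold on all of $\mathcal C$.

We claim that (4) holds on a dense subset of $\mathcal C$. Let $H\in\cG$ induce $h$, and apply Lemma \ref{push} to $h^{-1}(O)$. We obtain elements of $\mathcal C$, arbitrarily close to $HFH^{-1}$, whose unique minimal set meets $O$. For such a map every forward orbit meets $O$, and (4) follows by compactness.

By Baire's theorem, some $G\in\overline{\mathcal C}$ satisfies all these conditions. By (1) and subadditivity, $g$ is a pseudo-rotation with vector $\alpha$. By (2) it is uniquely ergodic, by (3) it has zero entropy, and by (4) it is minimal. It is isotopic to the identity, since isotopy classes are open and closed \cite{EK}. If $u(\alpha)>0$, then $G$ is $u$-positive and is a limit of elements of $\mathcal C$. So $(G,u)$ has type $j$, by Lemma \ref{type} and Proposition \ref{compute}.

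The invariant measure of $g$ has full support and no atom. By the Oxtoby--Ulam theorem \cite{OU,F}, some homeomorphism of $\T^n$ sends it to the Lebesgue measure. After composing with a linear automorphism, we may assume that this homeomorphism is homotopic to the identity. Let $g_j$ be the resulting conjugate of $g$, and let $G_j$ be its lift with rotation vector $\alpha$. Then $g_j$ preserves the Lebesgue measure and keeps all the properties above. In particular $(G_j,u)$ has type $j$ whenever $u(\alpha)>0$. By Proposition \ref{criterion}, $g_j$ satisfies (A) and (B).

Finally, suppose that $h_ig_lh_i^{-1}\to g_j$, where $h_i$ has a lift $H_i\in\cG$. Then $T_{z_i}H_iG_lH_i^{-1}\to G_j$ for suitable $z_i\in\Z^n$. These lifts have rotation vector $\alpha+z_i$. For large $i$ they satisfy (1) with $k=2$, which forces $z_i=0$. By Lemma \ref{type}(2),(3), the pairs $(G_j,u)$ and $(G_l,u)$ then have the same type. Hence $j=l$.
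\end{proof}

\section{Appendix}

The following standard fact was used in Proposition \ref{criterion}.

\begin{lemma}\label{finite}
A homeomorphism of $\T^n$ which has finite order and is homotopic to the identity is conjugate to a translation.
\end{lemma}

\begin{proof}
Let $\Gamma\subset\cG$ be the group generated by a lift and by the integer translations. It is abelian and contains $\Z^n$ with finite index, so it acts properly and cocompactly on $\R^n$. An element of $\cG$ of finite order has orbits of uniformly bounded diameter, so it is the identity by Newman's theorem \cite{N}. Thus $\Gamma$ is free abelian of rank $n$, and it acts freely.

The inclusion $\Z^n\subset\R^n$ extends uniquely to a homomorphism $\rho:\Gamma\to\R^n$, which is an isomorphism onto a lattice. So $\rho$ is induced by a homotopy equivalence from the closed aspherical manifold $\R^n/\Gamma$ to the torus $\R^n/\rho(\Gamma)$. By the topological rigidity of tori in dimension at least $5$, see \cite{HsW,KS}, this homotopy equivalence is homotopic to a homeomorphism. A lift of this homeomorphism lies in $\cG$ and conjugates each $G\in\Gamma$ to $T_{\rho(G)}$.
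\end{proof}

\begin{thebibliography}{BCLP}

\bibitem[ABD]{ABD} A. Avila, J. Bochi, D. Damanik, \emph{Opening gaps in the spectrum of strictly ergodic Schr\"odinger operators}, J. Eur. Math. Soc. 14 (2012).

\bibitem[BCLP]{BCLP} F. B\'eguin, S. Crovisier, F. Le Roux, A. Patou, \emph{Pseudo-rotations of the closed annulus: variation on a theorem of J. Kwapisz}, Nonlinearity 17 (2004).

\bibitem[BG]{BG} C. Bonatti, N. Guelman, \emph{Smooth conjugacy classes of circle diffeomorphisms with irrational rotation number}, arXiv:1207.2508.

\bibitem[Br]{Br} B. Bramham, \emph{Periodic approximations of irrational pseudo-rotations using pseudoholomorphic curves}, Ann. of Math. 181 (2015).

\bibitem[EK]{EK} R. Edwards, R. Kirby, \emph{Deformations of spaces of imbeddings}, Ann. of Math. 93 (1971).

\bibitem[FG]{FG} F. T. Farrell, A. Gogolev, \emph{The space of Anosov diffeomorphisms}, J. London Math. Soc. 89 (2014).

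\bibitem[F]{F} A. Fathi, \emph{Structure of the group of homeomorphisms preserving a good measure on a compact manifold}, Ann. Sci. \'Ecole Norm. Sup. 13 (1980).

\bibitem[FH]{FH} A. Fathi, M. Herman, \emph{Existence de diff\'eomorphismes minimaux}, Ast\'erisque 49 (1977).

\bibitem[Ha]{Ha} A. Hatcher, \emph{Concordance spaces, higher simple-homotopy theory, and applications}, Proc. Sympos. Pure Math. 32, Part 1 (1978).

\bibitem[HW]{HW} A. Hatcher, J. Wagoner, \emph{Pseudo-isotopies of compact manifolds}, Ast\'erisque 6 (1973).

\bibitem[He]{He} M. Herman, \emph{Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations}, Publ. Math. IH\'ES 49 (1979).

\bibitem[HS]{HS} W. C. Hsiang, R. W. Sharpe, \emph{Parametrized surgery and isotopy}, Pacific J. Math. 67 (1976).

\bibitem[HsW]{HsW} W. C. Hsiang, C. T. C. Wall, \emph{On homotopy tori II}, Bull. London Math. Soc. 1 (1969).

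\bibitem[I]{I} K. Igusa, \emph{What happens to Hatcher and Wagoner's formula for $\pi_0C(M)$ when the first Postnikov invariant of $M$ is nontrivial?}, Lecture Notes in Math. 1046 (1984).

\bibitem[KS]{KS} R. Kirby, L. Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Studies 88 (1977).

\bibitem[K]{K} J. Kwapisz, \emph{Combinatorics of torus diffeomorphisms}, Ergodic Theory Dynam. Systems 23 (2003).

\bibitem[Mi]{Mi} E. Militon, \emph{Conjugacy class of homeomorphisms and distortion elements in groups of homeomorphisms}, available on arXiv.

\bibitem[Mil]{Mil} J. Milnor, \emph{Lectures on the $h$-cobordism theorem}, Princeton University Press (1965).

\bibitem[N]{N} M. H. A. Newman, \emph{A theorem on periodic transformations of spaces}, Quart. J. Math. 2 (1931).

\bibitem[OU]{OU} J. Oxtoby, S. Ulam, \emph{Measure-preserving homeomorphisms and metrical transitivity}, Ann. of Math. 42 (1941).

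\bibitem[Si]{Si} J.-C. Sikorav, \emph{Formes diff\'erentielles ferm\'ees non singuli\`eres sur le $n$-tore}, Comment. Math. Helv. 57 (1982).

\bibitem[Y]{Y} J.-C. Yoccoz, \emph{Centralisateurs et conjugaison diff\'erentiable des diff\'eomorphismes du cercle}, Ast\'erisque 231 (1995).

\bibitem[Z]{Z} Z. Zhang, \emph{On topological genericity of the mode-locking phenomenon}, arXiv:1712.02481.

\end{thebibliography}

\end{document}
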